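# Geometric control of the hyperbolic Stokes system below $C^2$ boundary regularity: sharp time and exact decay rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geometric control condition in time $T$ implies observability in the same time $T$, and exponential stabilization, for the hyperbolic Stokes system. The result holds in every $C^{1,\alpha}$ domain, every $C^1$-Dini domain and every convex $C^1$ domain, with no assumption on the order of contact. This boundary regularity is new even for the scalar wave equation. In the smooth domains treated previously, we also prove the converse and determine the exact decay rate.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set of class $C^1$, with outer unit normal $\nu$. Let $V$ and $H$ be the closures of the divergence-free fields of $C_c^\infty(\Omega)^d$ in $H^1$ and in $L^2$. For $a\in C(\overline\Omega)$, $a\ge0$, consider

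$$\partial_t^2u-\Delta u+\nabla p+a\,\partial_tu=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\tag{1}$$

with data in $V\times H$ and energy $E=\frac12\int_\Omega(|\partial_tu|^2+|\nabla u|^2)$. *Observability in time $T$* means that the solutions of (1) with the damping term removed satisfy

$$E(0)\le C\int_0^T\!\!\int_\Omega a\,|\partial_tu|^2\,dx\,dt.\tag{2}$$

### Previous results

Chaves-Silva [C] proved observability from a neighbourhood of the boundary. To my knowledge, the best result for (1) is due to Chaves-Silva and Sun [CS]: if $\partial\Omega$ is $C^\infty$ and has no contact of infinite order with its tangent lines, then the geometric control condition (GCC) implies exponential decay, and (2) in an unspecified time. It rests on Sun's theorem [Su] that the *support* of a semiclassical measure propagates. The control time, the decay rate and the converse are not determined there.

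For the scalar wave equation in smooth domains, the sufficiency of GCC is due to Bardos, Lebeau and Rauch [BLR]. For its necessity see [BLR, BG]. The decay rate was found by Lebeau [L]. Burq [B] lowered the boundary regularity to $C^3$. The best result I know is that of Burq, Dehman and Le Rousseau [BDL], which covers $C^2$ domains and their small $W^{2,\infty}$ perturbations. (They also allow $C^1$ metrics; our metric is Euclidean.) The underlying transport equation of Gérard and Leichtnam [GL] was known for $C^{1,1}$ boundaries.

### New results

Call $\Omega$ **tame** if there are smooth vector fields $N_k$ and numbers $\delta_k>0$, $M_k\ge2$ with $\delta_k\log M_k\to0$ such that

$$|N_k-\nu|\le\delta_k\ \text{ on }\partial\Omega,\qquad |N_k|\le1\ \text{ and }\ \xi\cdot(\xi\cdot\nabla)N_k\ge-M_k|\xi|^2\ \text{ on }\overline\Omega .\tag{3}$$

There are two main families of examples.

* **The modulus of continuity $\omega$ of $\nu$ satisfies $\liminf_{r\to0}\omega(r)\log(1/r)=0$.** This includes all $C^{1,\alpha}$ and $C^1$-Dini domains. Take a partition of unity $(\chi_j)$ with supports of diameter at most $r$ and $\sum|\nabla\chi_j|\le C/r$. Sum $\chi_j\nu(x_j)$ over the supports that contain a boundary point $x_j$. This gives (3) with $\delta=\omega(r)$ and $M=C/r$.
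* **$\Omega$ is convex and $C^1$.** The signed distance to the boundary is convex, and its mollified gradients satisfy (3) with $M_k=2$.

A **ray** is a Lipschitz curve $\gamma:\mathbb R\to\overline\Omega$ such that

$$|\dot\gamma|=1\ \text{ a.e.},\qquad \ddot\gamma=-\nu(\gamma)\,\lambda,$$

for some Radon measure $\lambda\ge0$ supported in $\{t:\gamma(t)\in\partial\Omega\}$. These are the elastic bounce trajectories of nonsmooth mechanics [Sc]. In smooth domains they are projections of generalized bicharacteristics (Lemma 4). We shall see that rays form a nonempty compact set for locally uniform convergence. Put

$$\kappa(T)=\min_\gamma\int_0^Ta(\gamma(t))\,dt,\qquad \kappa_\infty=\lim_{T\to\infty}\frac{\kappa(T)}T=\sup_{T>0}\frac{\kappa(T)}T.$$

The function $\kappa$ is Lipschitz and superadditive. **GCC in time $T$** means that every ray meets $\{a>0\}$ during $(0,T)$, that is, $\kappa(T)>0$. For the converse statements we use a uniqueness property.

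**(U)** Each $(x,\xi)\in\Omega\times S^{d-1}$ is the initial datum of only one ray, and these rays are dense among all rays.

Let $r_*$ be the supremum of the $r$ such that $E(t)\le C_re^{-rt}E(0)$ for all solutions of (1) and all $t\ge0$. Let $r_{\rm sp}=\inf(-2\operatorname{Re}z)$, where $z$ runs over the eigenvalues of the generator of (1).

**Theorem 1.** *Let $\Omega$ be tame and let $a\in C(\overline\Omega)$, $a\ge0$.*

*(a) GCC in time $T$ implies (2) for the same $T$, and it implies $r_*>0$.*

*(b) One always has $r_*\ge\min(r_{\rm sp},\kappa_\infty)$.*

*(c) Assume (U). Then (2) holds if and only if GCC holds in time $T$, the energy decays exponentially if and only if GCC holds in some time, and*
$$r_*=\min(r_{\rm sp},\kappa_\infty).$$

*(d) If $\partial\Omega$ is $C^\infty$ with no contact of infinite order, then (U) holds and the rays are exactly those of [CS].*

*The same statements hold for the scalar wave equation with Dirichlet condition.*

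By duality, (a) gives exact controllability in time $T$ with controls in $\{a>0\}$. By Lemma 3 below, GCC persists under $C^1$-small deformations of $\Omega$, so each smooth example produces rough ones. I do not know whether tameness can be dropped for $C^1$ domains. It is used only in Step 5 of Section 4.

Theorem 1 follows from a propagation theorem for the energy density itself. Let $A$ be the positive Stokes operator, $\Lambda=A^{1/2}$, and $\Pi$ the orthogonal projection onto $H$. For a parameter $h\to0$, put $L=\Lambda-h^{-1}$.

**Theorem 2.** *Let $\Omega$ be tame and let $b\in C(\overline\Omega)$ be real. Let $w_h\in V$ satisfy $\|w_h\|_{L^2}=1$ and $\|Lw_h\|_{L^2}=O(1)$, and set $w_h(t)=\exp(-t(iL+\frac12\Pi b))w_h$. There are a subsequence and a probability measure $\mathbb P$ on rays such that, for all $t\in\mathbb R$ and $F\in C(\overline\Omega)$,*

$$\int_\Omega F|w_h(t)|^2dx\longrightarrow\int F(\gamma(t))\exp\Big(-\int_0^tb(\gamma(s))\,ds\Big)\,d\mathbb P(\gamma).\tag{4}$$

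*If the semiclassical measure $\mu_0$ of $(w_h)$ has its support in $\Omega\times S^{d-1}$, then $(\gamma(0),\dot\gamma(0))\in\operatorname{supp}\mu_0$ for every $\gamma\in\operatorname{supp}\mathbb P$.*

Flattening our boundaries would produce merely continuous metrics, so we proceed differently. Hadamard's variation formula allows us to smooth the boundary at the scale of one wavelength (Section 3). Rellich identities then bound the traces of all derivatives, and Chebyshev polynomials exclude the elliptic region (Section 4).

Several ideas are borrowed. Extension by zero, division of symbols and the boundary measure come from [GL]. The pressure estimate is in the spirit of [JK, Sh]. The construction of $\mathbb P$ adapts Ambrosio's superposition principle [AGS, §8.2], and the compactness–uniqueness argument comes from [BLR].

**Conventions.** Functions are complex-valued, and are extended by zero when regarded in $L^2(\mathbb R^d)$. We extend $\nu$ and $b$ to bounded continuous functions on $\mathbb R^d$. We fix $N\in C_c^\infty(\mathbb R^d)^d$ with $N\cdot\nu\ge1$ on $\partial\Omega$. We write $D=-ih\nabla$, and $\|\cdot\|$, $\|\cdot\|_\Gamma$ for the $L^2$ norms on the current domain and on its boundary. Also $\|v\|_n^2=\sum_{|\alpha|\le n}\|D^\alpha v\|^2$, and $H_h^n$, $n\in\mathbb Z$, denotes the corresponding Sobolev scale on $\mathbb R^d$.

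For bounded sequences $F,F'$ in $L^2(\mathbb R^d)^d$, the scalar semiclassical measure $\mu[F,F']$ is defined, along a subsequence, by
$$\langle\operatorname{Op}^w_h(\phi)F,F'\rangle\to\int\phi\,d\mu[F,F'],\qquad\phi\in C_c^\infty(\mathbb R^{2d}).$$
The following facts are standard [GL, Z]. The measure $\mu[F]=\mu[F,F]$ is positive, of mass at most $\limsup\|F\|^2$. The Cauchy–Schwarz inequality holds on Borel sets. Finally, $\mu[bF,F']=b\,\mu[F,F']$.

The proofs are written for the Stokes system. For the scalar equation, take $V=H_0^1$ and $H=L^2$, delete pressures and divergence constraints, and replace the Piola transform and $\operatorname{Lie}_X$ below by composition and $X\cdot\nabla$.

## 2. Rays

**Lemma 3.** *Let $X_n,\Xi_n:\mathbb R\to\mathbb R^d$ be uniformly bounded, with $X_n$ 1-Lipschitz. Suppose that $\dot\Xi_n=-\nu_n\lambda_n$, where $\lambda_n\ge0$ are Radon measures and*
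$$\operatorname{dist}(X_n,\partial\Omega)+|\nu_n-\nu(X_n)|\le\varepsilon_n\to0\qquad\lambda_n\text{-a.e.}$$
*Suppose also that $|\dot X_n-\Xi_n|+\operatorname{dist}((X_n,\Xi_n),\overline\Omega\times S^{d-1})\to0$ in $L^1_{\rm loc}$. Then every locally uniform limit $\gamma$ of $(X_n)$ is a ray. In particular, the set of rays is compact.*

*Proof.* For large $n$ we have $\frac d{dt}(N(X_n)\cdot\Xi_n)\le C-\frac12\lambda_n$. Hence $\lambda_n(I)\le C(1+|I|)$ for every interval $I$. Along a subsequence, $\lambda_n$ converges weakly to some $\lambda$, and $\Xi_n$ converges in $L^1_{\rm loc}$ by Helly's theorem. The limit of $\Xi_n$ is $\dot\gamma$, and all the conditions defining a ray follow by passing to the limit. ∎

**Lemma 4.** *If $\partial\Omega$ is $C^\infty$, every ray is the projection of a generalized bicharacteristic in the sense of [H, §24.3].*

*Proof.* Inside $\Omega$ a ray is straight. Near the boundary use normal coordinates $(y,x')$, $y\ge0$, in which $|\xi|^2-1=\eta^2-r(y,x',\xi')$. A ray satisfies
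$$\dot y=\eta,\quad \dot x'=-\tfrac12\partial_{\xi'}r,\quad\dot\xi'=\tfrac12\partial_{x'}r,\quad\dot\eta=\tfrac12\partial_yr+\lambda,\quad\eta^2=r.$$
Suppose that $y(0)=0$. There are three cases at time $0$.

If $r>0$, the constraint $y\ge0$ forces $\eta(0\pm)=\pm\sqrt r$. This is an isolated specular reflection.

If $r=0<\partial_yr$, then $\eta$ is continuous at $0$, $\eta(0)=0$, and $\dot\eta\ge c>0$ nearby. Thus $y>0$ for small $t\ne0$, and $\lambda=0$ near $0$.

If $r=0\ge\partial_yr$, integrate the relation $\frac d{dt}r=\partial_yr\,\dot y$ by parts. This gives
$$\eta(t)^2\le C|t|\sup_{|s|\le|t|}y(s)\le Ct^2\sup_{|s|\le|t|}|\eta(s)|.$$
So $\eta=O(t^2)$, and the curve is differentiable at $0$ with derivative equal to the gliding field.

These are the three defining properties of a generalized bicharacteristic. ∎

## 3. Smoothing the boundary at the scale of a wavelength

Write $\Omega=\{\rho<0\}$, where $\rho\in C^1(\mathbb R^d)$ is constant near infinity, vanishes exactly on $\partial\Omega$, and has $\nabla\rho\neq0$ there. Let $\varpi$ be the modulus of continuity of $\nabla\rho$. Let $\rho_s$ be the mollification of $\rho$ at scale $s$ by an even kernel. Then $\rho_s\to\rho$ in $C^1$, and

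$$|\partial_s\rho_s|\le C\varpi(s),\qquad s^k|\nabla^{k+1}\rho_s|\le C_k\varpi(s)\quad(k\ge1).\tag{5}$$

For small $s$, the set $\Omega_s=\{\rho_s<0\}$ is a smooth domain, with boundary $\Gamma_s$ and normal $\nu_s=\nabla\rho_s/|\nabla\rho_s|$. Sliding along the flow of $N$ maps $\Omega$ onto $\Omega_s$ by diffeomorphisms that tend to the identity in $C^1$. Hence the Poincaré, trace and $H^1$-extension constants are uniform in $s$. In particular, $\|v\|_\Gamma\le Ch^{-1/2}\|v\|_1$ for $0<h\le1$.

Let $V_s,A_s,\Pi_s$ be the objects attached to $\Omega_s$, with $\Omega_0=\Omega$ and with $\Pi_s$ acting on $L^2(\mathbb R^d)^d$. Put
$$B_s=\frac{h^2A_s-1}{2h},\qquad\text{so that}\quad B_0=L+\tfrac h2L^2,\quad |L|\le2|B_0|.$$
For $s>0$ and $u$ in the domain $H^2\cap V_s$ of $A_s$, define $f=B_su$, the pressure $q$ and the trace $g$ by

$$(-h^2\Delta-1)u+h\nabla q=2hf,\qquad\int_{\Gamma_s}q=0,\qquad g=h\partial_\nu u|_{\Gamma_s}.\tag{6}$$

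Then $\Delta q=0$ and $g\cdot\nu_s=0$. We shall use Rellich's identity: for a real smooth field $X$,

$$\int_{\Gamma_s}\!\Big(2\operatorname{Re}\big(\partial_\nu v\cdot\overline{X\cdot\nabla v}\big)-(X\cdot\nu_s)|\nabla v|^2\Big)=2\operatorname{Re}\!\int_{\Omega_s}\!\Delta v\cdot\overline{X\cdot\nabla v}+O\big(\|\nabla X\|_\infty\|\nabla v\|^2\big).\tag{7}$$

**Lemma 5.** *Uniformly for small $s>0$ and $0<h\le1$,*
$$\|u\|_1^2\le2\|u\|^2+2h\|f\|\|u\|,\qquad \|g\|_\Gamma^2+\|q\|_\Gamma^2+\|q\|^2\le C\|u\|_1(\|u\|_1+\|f\|).$$

*Proof.* The first bound follows by pairing (6) with $u$. The field
$$\operatorname{Lie}_Xu=X\cdot\nabla u-u\cdot\nabla X+(\operatorname{div}X)u$$
is divergence-free. Its trace $(X\cdot\nu_s)\partial_\nu u$ is tangential, so it is orthogonal to gradients. Pairing (6) with $\operatorname{Lie}_Nu$ therefore eliminates the pressure. Using (7) and $2\operatorname{Re}\int u\cdot\overline{N\cdot\nabla u}=-\int(\operatorname{div}N)|u|^2$, we obtain the bound on $g$.

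Let $v$ be harmonic and smooth up to the boundary. The trace and Poincaré inequalities give $\|\nabla v\|\le C\|\partial_\nu v\|_\Gamma$. Then (7) with $X=N$ gives $\|\nabla v\|_\Gamma\le C\|\partial_\nu v\|_\Gamma$. Since $u$ and $f$ are orthogonal to $\nabla v$,
$$\int_{\Gamma_s}q\,\partial_\nu v=\int_{\Omega_s}\nabla q\cdot\nabla v=h\int_{\Omega_s}\Delta u\cdot\nabla v=\int_{\Gamma_s}g\cdot\nabla v.$$
As $\partial_\nu v$ is an arbitrary smooth function of mean zero, $\|q\|_\Gamma\le C\|g\|_\Gamma$.

Finally, let $v$ be any smooth function vanishing on $\Gamma_s$. Then $\int q\,\Delta v=\int_{\Gamma_s}q\,\partial_\nu v$, and $\|\partial_\nu v\|_\Gamma\le C\|\Delta v\|$ by (7). Hence $\|q\|\le C\|q\|_\Gamma$. ∎

**Lemma 6.** *For every $\psi\in C_0(\mathbb R)$, $\ \|\psi(B_h)\Pi_h-\psi(B_0)\Pi_0\|_{L^2\to L^2}\to0$ as $h\to0$.*

*Proof.* Fix $h$ and put $R_s=(B_s-i)^{-1}\Pi_s$. This is the solution operator on $V_s$ for the form
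$$\mathcal Q(u,w)=\frac h2\int\nabla u:\nabla\bar w-\Big(\frac1{2h}+i\Big)\int u\cdot\bar w.$$
Fix $F,G\in C_c^\infty(\mathbb R^d)^d$ and $s>0$. The fields $u=R_sF$ and $w=R_s^*G$ are smooth up to $\Gamma_s$.

Choose a smooth family of diffeomorphisms $\Phi_\tau:\Omega_s\to\Omega_{s+\tau}$ with $\Phi_0=\mathrm{id}$ and initial velocity $X$. By (5), $|X\cdot\nu_s|\le C\varpi(s)$ on $\Gamma_s$. The Piola transform
$$u_\tau=\big((\det\Phi_\tau')^{-1}\Phi_\tau'\,u\big)\circ\Phi_\tau^{-1}$$
is an isomorphism $V_s\to V_{s+\tau}$, and $\dot u:=\partial_\tau u_\tau|_{\tau=0}=-\operatorname{Lie}_Xu$. The pulled-back variational problems depend smoothly on $\tau$. Hence $R_{s+\tau}F-u_\tau$ and $R_{s+\tau}^*G-w_\tau$ are $O(\tau)$ in $H^1$. Expanding $\mathcal Q$ on these two differences gives
$$\langle R_{s+\tau}F,G\rangle=\langle u_\tau,G\rangle+\langle F,w_\tau\rangle-\mathcal Q(u_\tau,w_\tau)+O(\tau^2).$$

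Put $I=\frac h2\int_{\Gamma_s}(X\cdot\nu_s)\,\partial_\nu u\cdot\partial_\nu\bar w$. Since $\dot u$ and $\dot w$ are orthogonal to gradients, Green's formula on $\Omega_s$ gives
$$\mathcal Q(u,\dot w)=\langle F,\dot w\rangle-I,\qquad\mathcal Q(\dot u,w)=\langle\dot u,G\rangle-I.$$
The motion of the boundary adds $I$ to the derivative of $\mathcal Q(u_\tau,w_\tau)$, and nothing to the other two terms. We obtain Hadamard's formula $\frac d{ds}\langle R_sF,G\rangle=I$.

We have $\|u\|,\|B_su\|\le\|F\|$, and likewise for $w$. Lemma 5 therefore gives
$$\Big|\frac d{ds}\langle R_sF,G\rangle\Big|\le C\,\frac{\varpi(s)}h\,\|F\|\|G\|.$$

As $s\to0$, $R_sF$ stays bounded in $H^1(\mathbb R^d)$. Every weak limit is divergence-free and supported in $\overline\Omega$, so it belongs to $V$ [T, Ch. I, §1]. Testing against divergence-free fields in $C_c^\infty(\Omega)^d$ identifies it as $R_0F$. Integration over $0<s<h$ now yields
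$$\|R_h-R_0\|\le C\varpi(h).$$
This proves the lemma for $\psi(t)=(t\mp i)^{-1}$. The maps $\psi\mapsto\psi(B_s)\Pi_s$ are contractive $*$-homomorphisms, so the Stone–Weierstrass theorem gives the general case. ∎

## 4. The boundary inequality

Call a real smooth function $\phi(x,\xi)$ **admissible** if $\nu(x)\cdot\nabla_\xi\phi(x,\xi)\ge0$ whenever $x\in\partial\Omega$ and $|\xi|\le1$.

**Proposition 7.** *Fix $K$. Let $u=u_h$ be bounded in $L^2$ and lie in the spectral subspace $\{|B_h|\le K\}$ on $\Omega_h$. Put $f=B_hu$.*

*(i) If $\vartheta\in C_c^\infty(\mathbb R^d)$ equals $1$ near $S^{d-1}$, then $(1-\vartheta(D))u\to0$ in $L^2(\mathbb R^d)$. In particular, $\mu=\mu[u]$ and $\sigma=\mu[f,u]$ are carried by $\overline\Omega\times S^{d-1}$.*

*(ii) If $\Omega$ is tame, then for every admissible $\phi$,*
$$\mathcal L(\phi):=\int\xi\cdot\nabla_x\phi\,d\mu-2\operatorname{Im}\int\phi\,d\sigma\ \ge\ 0.\tag{8}$$

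*Proof.* We work on $\Omega_h$ with the notation (6), and extract subsequences freely.

We first recall local regularity for the no-slip problem $-\Delta v+\nabla p=F$, $\operatorname{div}v=0$. The quantity $\|v\|_{H^{n+2}}+\|\nabla p\|_{H^n}$ on a unit patch is bounded by $C(\|F\|_{H^n}+\|v\|_{H^1})$ on a larger patch. The constant depends only on $n$ and the smoothness of the boundary. See [G, §§IV.4–5]; Nečas's inequality removes the pressure from the right side.

By (5), the domains $h^{-1}\Omega_h$ are uniformly smooth at unit scale. Also, $(h^2A_h)^ju$ is bounded for every $j$. Summing the local estimates and iterating gives

$$\|u\|_n+\|f\|_n+\|Dq\|_n=O(1)\quad\text{for every }n.\tag{9}$$

**Step 1: all traces are bounded.** On $\Gamma_h$ put
$$J_n=\sum_{|\alpha|\le n+1}|D^\alpha u|+\sum_{|\alpha|\le n}|D^\alpha q|.$$
We claim that

$$\|J_n\|_\Gamma=O(1)\quad\text{for every }n.\tag{10}$$

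The case $n=0$ is Lemma 5. Let $n\ge1$ and assume the claim for $n-1$.

Fix $x_0\in\partial\Omega$ and rotate so that $\nu(x_0)=e_d$. Given a small $\delta>0$, choose a smooth $\chi\ge0$, equal to $1$ near $x_0$, such that $|\nu_h-e_d|\le\delta$ on $\operatorname{supp}\chi$ for small $h$. In this step $C$ depends only on $n$ and $d$, while the $O(1)$ terms may depend on $\chi$. With $D'=(D_1,\dots,D_{d-1})$, put
$$G=\sum_{|\beta|=n}|D'^\beta D_du|,\qquad P=\sum_{|\beta|=n}|D'^\beta q|,\qquad \mathcal E=\delta J_n+J_{n-1}+h\sum_{|\alpha|<n}|D^\alpha f|.$$
By induction, (9) and the trace inequality, $\|\mathcal E-\delta J_n\|_\Gamma=O(1)$.

The operators $D_j-(\nu_{h,j}/\nu_{h,d})D_d$, $j<d$, are tangent to $\Gamma_h$, so their products annihilate $u$ there. Expanding these products and using (5) gives, on $\Gamma_h\cap\operatorname{supp}\chi$,

$$|D'^\beta u|\le C\mathcal E\qquad(|\beta|=n+1).\tag{11}$$

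The equations read
$$D_du_d=-D'\cdot u',\qquad D_d^2u=-|D'|^2u-iDq+u+2hf,\qquad D_d^2q=-|D'|^2q.$$
The first two give $iD_dq=D_dD'\cdot u'-|D'|^2u_d+u_d+2hf_d$. The last two eliminate repeated $D_d$ derivatives. Consequently,

$$|D'^\beta D_dq|\le C(G+\mathcal E)\quad(|\beta|=n-1),\qquad J_n\le C(G+P+\mathcal E).\tag{12}$$

Now multiply (7) by $h^2$ and take $X=\chi e_d$. The boundary integrand becomes
$$\chi\big(|D_dv|^2-|D'v|^2+O(\delta)|Dv|^2\big).$$
For the harmonic functions $v=D'^\beta q$ with $|\beta|=n-1$, the right side is $O(1)$ by (9). With (12), this gives

$$\int_{\Gamma_h}\chi P^2\le C\int_{\Gamma_h}\chi(G^2+\mathcal E^2+J_n\mathcal E)+O(1).\tag{13}$$

Next take $v=D'^\beta u$ and $\pi=D'^\beta q$ with $|\beta|=n$. Then $h^2\Delta v=-v+h\nabla\pi-2hD'^\beta f$ and $\operatorname{div}v=0$. After integration by parts, (9) shows that the right side equals
$$\int_{\Gamma_h}\chi\Big(-\nu_{h,d}|v|^2+2\operatorname{Re}\big(\pi\,\nu_h\cdot h\partial_d\bar v\big)\Big)+O(1).$$
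By (11), $|v|+|D'v|\le C\mathcal E$. Also $|\nu_h\cdot D_dv|\le|D'\cdot v'|+\delta J_n\le C\mathcal E$. Therefore

$$\int_{\Gamma_h}\chi G^2\le C\int_{\Gamma_h}\chi(\mathcal E^2+J_n\mathcal E)+O(1).\tag{14}$$

Combining (12)–(14) with Young's inequality,
$$\int\chi J_n^2\le C\int\chi\mathcal E^2+O(1)\le C\delta^2\int\chi J_n^2+O(1).$$
Choose $\delta$ small enough to absorb the last integral, and cover $\partial\Omega$ by finitely many such neighbourhoods. This proves (10). The same bounds hold for $f$, which lies in the same spectral subspace.

**Step 2: interior limits.** Underlining denotes extension by zero. We have $D_j\underline v-\underline{D_jv}=ih\nu_{h,j}v\,\delta_{\Gamma_h}$. By the trace inequality, $\|hv\,\delta_{\Gamma_h}\|_{H_h^{-1}}\le Ch^{1/2}\|v\|_\Gamma$. Thus (10) gives
$$D^\alpha\underline F-\underline{D^\alpha F}\to0\quad\text{in }H_h^{-|\alpha|},\qquad F\in\{u,f\}.$$
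Green's formula for the harmonic function $D^\beta q$, together with (10), gives

$$\|DD^\beta q\|^2=O(h).\tag{15}$$

Since $u$ vanishes on $\Gamma_h$,
$$(|D|^2-1)\underline u=2h\underline f-\underline{h\nabla q}+hg\,\delta_{\Gamma_h}\to0\quad\text{in }H_h^{-1}.$$
Hence $(1-\vartheta(D))\underline u\to0$ in $H^1_h$, and likewise for $f$. This proves (i).

For smooth $\chi$, $F,F'\in\{u,f\}$ and $|\beta|\le1$, it follows that

$$\int_{\Omega_h}\chi\,D^\alpha F\cdot\overline{D^\beta F'}\to\int\chi\,\xi^{\alpha+\beta}\,d\mu[F,F'].\tag{16}$$

Indeed, first replace $D^\beta F'$ by $D^\beta\vartheta(D)\underline{F'}$, which is bounded in every $H_h^n$. Then replace $\underline{D^\alpha F}$ by $D^\alpha\underline F$.

By (6) and (15), $D^\alpha u=|D|^2D^\alpha u+o(1)$ in $L^2(\Omega_h)$. One integration by parts, using (10), (15) and $\|q\|=O(1)$, then gives

$$\int_{\Omega_h}\chi\,D^\alpha u\ \overline{D^\beta q}\to0\quad\text{for all }\alpha,\beta.\tag{17}$$

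**Step 3: $\mathcal L$ is a boundary term.** Put $v=D^\alpha u$ and $\pi=D^\alpha q$, and let $\chi$ be real and smooth. Green's formula and (6) give
$$\begin{aligned}\int_{\Gamma_h}\chi\,v\cdot\overline{(g-q\nu_h)}={}&2\int_{\Omega_h}\chi\,(D^\alpha f\cdot\bar u-v\cdot\bar f)\\&-\sum_j\int_{\Omega_h}\partial_j\chi\,\big(h\partial_jv\cdot\bar u-v\cdot h\partial_j\bar u-\pi\bar u_j+v_j\bar q\big).\end{aligned}$$
By (16) and (17), the right side tends to $-2i\mathcal L(\chi\xi^\alpha)$.

For a real polynomial $\phi=\sum c_\alpha(x)\xi^\alpha$ with continuous coefficients, define
$$\mathcal L_h(\phi)=\frac i2\int_{\Gamma_h}\sum_\alpha c_\alpha D^\alpha u\cdot\overline{(g-q\nu_h)}.$$
We have shown that $\mathcal L_h(\phi)\to\mathcal L(\phi)$ when the coefficients are smooth. In general, (10) gives

$$\limsup|\mathcal L_h(\phi)|\le C_{\deg\phi}\max_\alpha\sup_{\partial\Omega}|c_\alpha|.\tag{18}$$

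By (i), $\mathcal L$ vanishes on multiples of $|\xi|^2-1$. By (18) and density, $\mathcal L_h((|\xi|^2-1)\phi)\to0$ also when the coefficients are only continuous.

**Step 4: the boundary measure.** For $x\in\partial\Omega$, write $\xi=\zeta+\eta\nu(x)$ with $\zeta\perp\nu(x)$. Polynomial division in $\eta$ gives
$$\phi=\phi_0(x,\zeta)+\eta\,\phi_1(x,\zeta)+(|\xi|^2-1)\phi_2(x,\xi).$$
The $\phi_j$ are polynomials with continuous coefficients, and

$$\phi_1(x,\zeta)=\frac{\phi(x,\zeta+\eta\nu)-\phi(x,\zeta-\eta\nu)}{2\eta},\qquad\eta^2=1-|\zeta|^2.\tag{19}$$

In (19), $\eta$ is imaginary when $|\zeta|>1$.

By (5), $\nu_h\to\nu$ and $D^\alpha\nu_h\to0$ uniformly on $\Gamma_h$, for $\alpha\neq0$. In view of (10), we may replace $\nu$ by $\nu_h$ and commute $\nu_h$ with $D$, with errors $o(1)$ in $L^2(\Gamma_h)$.

Let $D_T=D-\nu_h(\nu_h\cdot D)$, which is tangential. On $\Gamma_h$ we have $D_T^\alpha u=0$ and $(\nu_h\cdot D)u=-ig$. Moreover $\nu_h\cdot D_T^\alpha g=o(1)$, because $\nu_h\cdot g=0$. So the pressure disappears, and
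$$\mathcal L_h(\phi)=\frac12\int_{\Gamma_h}\phi_1(x,D_T)g\cdot\bar g+o(1).$$

Take a partition of unity $\sum\chi_j^2=1$ subordinate to graph charts. In each chart, the parametrization $\iota_h(y)$ of $\Gamma_h$ converges in $C^1$ to the parametrization $\iota$ of $\partial\Omega$. There $D_T=W_h(y)D_y$, where the matrices $W_h$ converge uniformly to some $W$ and $D_y^\alpha W_h\to0$ for $\alpha\ne0$.

By (10), $(\chi_jg)\circ\iota_h$ is bounded in every $H_h^n(\mathbb R^{d-1})$. Its semiclassical measure thus has finite moments and computes the limits for polynomial symbols. Multiply this measure by half the surface Jacobian, push it forward by $(y,\xi')\mapsto(\iota(y),W(y)\xi')$, and sum over $j$. We obtain a positive measure $\ell$ on $T\partial\Omega$, with finite moments, such that

$$\mathcal L(\phi)=\int\phi_1\,d\ell\tag{20}$$

for all real polynomials $\phi$ with smooth coefficients.

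**Step 5: $\ell$ is carried by $\{|\zeta|\le1\}$.** Take $N_k$ as in (3), with $k$ large, and let $n$ be the largest odd integer not exceeding $1/(3\delta_k)$. Put
$$\Phi(z)=\sin(n\arcsin z)-n^2z,\qquad\phi(x,\xi)=\Phi(N_k(x)\cdot\xi).$$
Up to sign, $\sin(n\arcsin z)$ is the Chebyshev polynomial of degree $n$. Hence $-2n^2\le\Phi'\le0$ and $|\Phi|\le2n^2$ on $[-1,1]$. By (3) and the definition of $\mathcal L$,
$$\mathcal L(\phi)\le Cn^2M_k,$$
with $C$ independent of $k$.

For $|\zeta|\le1$, (19) gives $\phi_1\ge-2n^2$. For $|\zeta|^2=1+t^2$ with $t>0$, put $c=N_k\cdot\nu\in[\frac12,1]$ and write
$$N_k\cdot\zeta+ict=\sin(\theta+i\tau),\qquad|\theta|<\tfrac\pi2,\quad\tau>0.$$
Taking imaginary parts gives $\sinh\tau\ge t/2$, and so $\cosh\tau\ge|\zeta|/2$. Since $|N_k\cdot\zeta|\le\delta_k|\zeta|$, taking real parts gives $|\sin\theta|\le2\delta_k$. Thus $|n\theta|\le\pi/3$, and
$$\phi_1=\frac{\cos(n\theta)\sinh(n\tau)}t-cn^2\ \ge\ \frac{\sinh(n\tau)}{4\sinh\tau}-n^2\ \ge\ \frac14\Big(1+\frac t2\Big)^{n-1}-n^2.$$
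Substituting in (20),
$$\int_{|\zeta|>1}\Big(1+\tfrac12\sqrt{|\zeta|^2-1}\Big)^{n-1}d\ell\le Cn^2M_k.$$
As $k\to\infty$ we have $n\to\infty$, and the right side is $e^{o(n)}$ by tameness. Hence $\ell(\{|\zeta|>1\})=0$.

**Step 6: conclusion.** By (19), formula (20) now reads
$$\mathcal L(\phi)=\frac12\int\!\!\int_{-1}^1\nu\cdot\nabla_\xi\phi\big(x,\zeta+\tau\sqrt{1-|\zeta|^2}\,\nu\big)\,d\tau\,d\ell.$$
Polynomial approximation in $C^1$ extends this to every smooth $\phi$. The right side is nonnegative when $\phi$ is admissible. ∎

## 5. Proof of Theorem 2

Let $\mathcal M$ be the space of bounded sequences $u=(u_h)$ in $L^2(\mathbb R^d)^d$ such that
$$\lim_{K\to\infty}\limsup_{h\to0}\|u-1_{[-K,K]}(B_0)\Pi_0u\|=0.$$
Continuous cutoffs define the same space. So, by Lemma 6, we may replace $(B_0,\Pi_0)$ by $(B_h,\Pi_h)$ in this definition.

The space $\mathcal M$ is closed for the seminorm $\limsup\|\cdot\|$ and is stable under $\Pi$ and $e^{-itL}$. It contains every bounded sequence in $H$ for which $Lu$ is bounded.

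**Lemma 8.** *Let $u\in\mathcal M$.*

*(i) The measure $\mu[u]$ is carried by $\overline\Omega\times S^{d-1}$, and its projection is the weak limit of $|u|^2dx$.*

*(ii) If $u_h\in V$ and $Lu\in\mathcal M$, then (8) holds with $\mu=\mu[u]$ and $\sigma=\mu[Lu,u]$.*

*(iii) $bu\in\mathcal M$ for every bounded continuous $b$.*

*Proof.* Take $\psi\in C_c(\mathbb R;[0,1])$ equal to $1$ near $0$, and put $u^K=\psi(B_h/K)\Pi_hu$. Then $\limsup_h\|u^K-u\|\to0$ as $K\to\infty$. So Proposition 7(i) passes to $u$, which gives (i).

In case (ii), Lemma 6 and $B_0=L+\frac h2L^2$ give $B_hu^K=\psi(B_0/K)Lu+o(1)$. Hence also $\limsup_h\|B_hu^K-Lu\|\to0$. The measures converge in total variation, and (8) passes to the limit.

For (iii), we may assume by approximation that $b\in C_c^\infty$ is real and that $u$ is as in Proposition 7. On $\Omega_h$, write $(1-\Pi_h)(bu)=\nabla v$ with $v$ of mean zero. The uniform extension property gives
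$$\|\nabla v\|^2=-\int(\nabla b\cdot u)\bar v\le C\|u\|_{H^{-1}(\mathbb R^d)}\|\nabla v\|.$$
Here $H^{-1}$ is the ordinary Sobolev space. Proposition 7(i), with $\vartheta=0$ near the origin, shows that $\|u\|_{H^{-1}}\to0$. Thus $(1-\Pi_h)(bu)\to0$.

For $R\ge1$, put $F=1_{\{|B_h|>R\}}\Pi_h(bu)$ and $w=B_h^{-1}F$, and let $q_w$ be the pressure of $w$. Then $\|w\|\le C/R$, and Lemma 5 gives $\|w\|_1+\|q_w\|\le CR^{-1/4}$. By Green's formula,
$$\|F\|^2=\langle bu,B_hw\rangle=\langle bf,w\rangle+\frac12\sum_j\int\partial_jb\,\big(u\cdot h\partial_j\bar w-h\partial_ju\cdot\bar w-u_j\bar q_w+q\bar w_j\big).$$
The right side is $O(R^{-1/4})$ uniformly in $h$. Hence $bu\in\mathcal M$. ∎

**The transport equation.** Put $U(t)=\exp(-t(iL+\frac12\Pi b))$. This group preserves $\mathcal M$. Indeed, its Dyson series converges uniformly in $h$, and each integrand preserves $\mathcal M$ by Lemma 8(iii). The integrals do so too, by Fatou's lemma and dominated convergence.

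Since $\partial_tw_h(t)=U(t)\partial_tw_h(0)$ is locally bounded, there is one subsequence along which $\mu_t=\mu[w_h(t)]$ exists for every $t$. The family $\mu_t$ is weakly continuous. We claim that

$$\mathcal T(\phi):=\iint(\partial_t\phi+\xi\cdot\nabla_x\phi-b\phi)\,d\mu_t\,dt\ge0\tag{21}$$

whenever $\phi\in C_c^\infty(\mathbb R\times\mathbb R^{2d})$ and each $\phi(t,\cdot)$ is admissible.

By approximation, it suffices to prove this with $w_h$ replaced by $\psi(B_0/K)w_h$. Then $\partial_tw_h(0)\in\mathcal M$. Therefore $w=w_h(t)$, $\partial_tw$ and $Lw$ belong to $\mathcal M$ for every $t$. We have
$$\frac d{dt}\langle\operatorname{Op}_h^w(\phi)w,w\rangle=\langle\operatorname{Op}^w_h(\partial_t\phi)w,w\rangle+2\operatorname{Im}\langle\operatorname{Op}^w_h(\phi)Lw,w\rangle-\operatorname{Re}\langle\operatorname{Op}^w_h(\phi)\Pi bw,w\rangle.$$
By Lemma 8(iii), $\Pi bw-bw\to0$. By Lemma 8(ii), the upper limit of the right side is then at most the inner integral in (21). The left side is uniformly bounded and has integral zero, so Fatou's lemma proves (21).

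Thus $\nu\cdot\nabla_\xi\phi\mapsto\mathcal T(\phi)$ is a well-defined positive functional on a subspace of $C_c(\mathbb R\times\partial\Omega\times\{|\xi|\le1\})$. This subspace majorizes every element, as one sees by taking $\phi=\chi(t)N\cdot\xi$, cut off for large $\xi$. By M. Riesz's extension theorem, there is a positive Radon measure $m$ on this set such that

$$\partial_t\mu+\operatorname{div}_x(\xi\mu)-\operatorname{div}_\xi(\nu m)+b\mu=0,\qquad\mu=\mu_t\,dt.\tag{22}$$

**Superposition.** Let a superscript $\varepsilon$ denote mollification at scale $\varepsilon$ in $(t,x,\xi)$. Put
$$\varrho=\mu^\varepsilon+\varepsilon,\qquad Y=\frac{\big((\xi\mu)^\varepsilon,\,-(\nu m)^\varepsilon\big)}\varrho,\qquad b_\varepsilon=\frac{(b\mu)^\varepsilon}\varrho.$$
By (22), $\partial_t\varrho+\operatorname{div}(\varrho Y)+b_\varepsilon\varrho=0$. The field $Y$ is smooth and supported inside a fixed ball $\mathcal B\subset\mathbb R^{2d}$.

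Let $(X_t,\Xi_t)$ be its flow, and let $\mathbb E$ denote integration over initial points against $\varrho(0)1_{\mathcal B}$. This measure has total mass tending to $1$. The method of characteristics gives

$$\int_{\mathcal B}F\varrho(t)=\mathbb E\Big[F(X_t,\Xi_t)\exp\Big(-\int_0^tb_\varepsilon(s,X_s,\Xi_s)\,ds\Big)\Big].\tag{23}$$

Since $|b_\varepsilon|\le\|b\|_\infty$, the law of $(X_t,\Xi_t)$ is at most $C_t\,\varrho(t)1_{\mathcal B}$. Consider the bounded quantity
$$e(t)=|\dot X_t-\Xi_t|+|b_\varepsilon(t,X_t,\Xi_t)-b(X_t)|+\operatorname{dist}\big((X_t,\Xi_t),\overline\Omega\times S^{d-1}\big).$$
We have $|(\xi\mu)^\varepsilon-\xi\mu^\varepsilon|\le\varepsilon\mu^\varepsilon$ and $|(b\mu)^\varepsilon-b\mu^\varepsilon|\le o(1)\mu^\varepsilon$. Also, $\mu^\varepsilon$ is supported within distance $\varepsilon$ of $\overline\Omega\times S^{d-1}$. Hence $\mathbb E\,e(t)\to0$ for each $t$, and therefore
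$$\mathbb E\,e_*\to0,\qquad e_*=\int e(t)\exp(-|t|)\,dt.$$

The paths $X$ are bounded and 1-Lipschitz, so their laws have a weak limit $\mathbb P$. Letting $\varepsilon\to0$ in (23) with $F=F(x)$, and using Lemma 8(i), gives (4).

By Markov's inequality, every $\gamma\in\operatorname{supp}\mathbb P$ is a limit of paths $X$ along which $e_*\to0$. Lemma 3 applies to these paths, with $\lambda_n=(m^\varepsilon/\varrho)\,dt$ and $\nu_n=(\nu m)^\varepsilon/m^\varepsilon$. So $\gamma$ is a ray.

For the last assertion of Theorem 2, add $\operatorname{dist}((X_0,\Xi_0),\operatorname{supp}\mu_0)$ to $e_*$. Its expectation also tends to $0$, and $\Xi$ is constant while $X$ stays away from the boundary. ∎

## 6. Proof of Theorem 1

Put $z_\pm=\frac12(\Lambda u\pm i\partial_tu)$, $Z=(z_+,z_-)\in H\times H$ and $\mathsf a=\Pi a\Pi$. Then $E=\|Z\|^2$, and (1) becomes
$$\partial_tZ=\mathcal AZ,\qquad\mathcal A=-i\mathcal S-\tfrac12\mathcal C,\qquad\mathcal S=\begin{pmatrix}\Lambda&0\\0&-\Lambda\end{pmatrix},\qquad\mathcal C=\begin{pmatrix}\mathsf a&-\mathsf a\\-\mathsf a&\mathsf a\end{pmatrix}.$$
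Here $\langle\mathcal CZ,Z\rangle=\int a|\partial_tu|^2$. Both $\mathcal S$ and $\mathcal A$ have compact resolvent. The symmetry $u\mapsto\bar u$ exchanges positive and negative frequencies.

A Stokes eigenfunction with eigenvalue $\tau^2$ satisfies $\Delta(\Delta+\tau^2)u=0$, so it is real-analytic in $\Omega$. This gives unique continuation:

**(UC)** If $a\not\equiv0$, no eigenvector of $\mathcal S$ lies in $\ker\mathcal C$.

### Observability in time $T$

Let $\mathcal G_T=\int_0^Te^{it\mathcal S}\mathcal Ce^{-it\mathcal S}dt$. Then (2) says that $\mathcal G_T\ge c>0$.

Take a real $\psi\in C_c^\infty(\mathbb R)$ with $\int\psi^2=1$. Put $k=|\hat\psi|^2/2\pi$ and $Z_\tau=\psi(\mathcal S-\tau)Z$. Plancherel's theorem gives
$$\int\|Z_\tau\|^2d\tau=\|Z\|^2,\qquad\int\langle\mathcal G_TZ_\tau,Z_\tau\rangle\,d\tau=\int(1_{[0,T]}*k)(t)\,\langle\mathcal Ce^{-it\mathcal S}Z,e^{-it\mathcal S}Z\rangle\,dt.$$
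Given $\varepsilon>0$, dilate $\psi$ so that the last expression is within $\varepsilon\|Z\|^2$ of $\langle\mathcal G_TZ,Z\rangle$.

For this fixed $\psi$ and all sufficiently large $|\tau|$, uniformly in $Z$,
$$\langle\mathcal G_TZ_\tau,Z_\tau\rangle\ge(\kappa(T)-\varepsilon)\|Z_\tau\|^2.$$
Indeed, by symmetry, a normalized sequence of counterexamples may be taken of the form $(w_h,0)$, with $h=1/\tau\to0$ and $Lw_h$ bounded. By Theorem 2 with $b=0$, the left side then tends along a subsequence to $\int\!\int_0^Ta(\gamma)\,dt\,d\mathbb P\ge\kappa(T)$, a contradiction.

Bounded values of $\tau$ contribute only an operator of finite rank. So the essential spectrum of $\mathcal G_T$ lies in $[\kappa(T),\infty)$.

Suppose that $\kappa(T)>0$. It remains to show that $\ker\mathcal G_T=0$. For $T'$ near $T$, the spaces $\ker\mathcal G_{T'}$ are finite-dimensional and nonincreasing in $T'$. Hence $\ker\mathcal G_{T_1}=\ker\mathcal G_{T_2}$ for some $T_1<T_2\le T$ near $T$. This space is invariant under $e^{-it\mathcal S}$ for $0\le t\le T_2-T_1$, and so for all $t\ge0$. If it were nonzero, it would contain an eigenvector of $\mathcal S$, contrary to (UC). This proves (2).

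### The lower bound on the decay rate

We have $0\le r_*\le r_{\rm sp}$, and $r_*$ is finite because $\mathcal C$ is bounded. There are two cases.

Suppose first that $\mathcal A$ has an eigenvalue on the line $\operatorname{Re}z=-r_*/2$. Then $r_*=r_{\rm sp}$. Moreover $r_*>0$ if $a\not\equiv0$. Indeed, an eigenvector with imaginary eigenvalue would lie in $\ker\mathcal C$ and be an eigenvector of $\mathcal S$, contrary to (UC).

Otherwise we use the Gearhart–Prüss theorem [P]: on a Hilbert space, the growth bound of a semigroup is the infimum of the $c$ such that the resolvent exists and is bounded on $\{\operatorname{Re}z>c\}$. The growth bound here is $-r_*/2$. A bound for the resolvent on that line would extend to a strip around it and contradict the theorem.

By symmetry, there are therefore $h\to0$ and unit vectors $Z_h=(z_+,z_-)$ with $(\mathcal A+r_*/2+i/h)Z_h\to0$. The second component gives $(\Lambda+h^{-1})z_-=O(1)$, so $z_-\to0$. The first then gives
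$$\big(iL+\tfrac12\mathsf a-\tfrac12r_*\big)z_+\to0.$$
Theorem 2 applies to $w_h=z_+/\|z_+\|$ with $b=a$, and $w_h(t)=e^{-r_*t/2}w_h+o(1)$. Taking $F=1$ in (4) gives $e^{-r_*T}\le e^{-\kappa(T)}$ for every $T$. Thus $r_*\ge\kappa_\infty$.

The two cases prove (b). They also complete (a), since GCC implies $a\not\equiv0$ and $\kappa_\infty>0$.

### Wave packets and the proof of (d)

Let $(x_0,\xi_0)\in\Omega\times S^{d-1}$. Choose coordinates $x=(x_1,x'')$ in which $x_0=0$ and $\xi_0=e_1$. For small $\varepsilon$, and nonzero $\varphi_1\in C_c^\infty(-\varepsilon,\varepsilon)$ and $\varphi_2\in C_c^\infty(\mathbb R^{d-1})$, put
$$\Psi=e^{ix_1/h}\varphi_1(x_1)\varphi_2(h^{-1/4}x''),\qquad w_h=c_h(-D_2\Psi,D_1\Psi,0,\dots,0),\qquad\|w_h\|=1.$$
(In the scalar case take $w_h=c_h\Psi$.) Then $w_h\in V$ and $(-h^2\Delta-1)w_h=O(h)$ in $L^2$. Hence $Lw_h$ is bounded. Moreover,
$$\operatorname{supp}\mu_0\subset\{(x_0+s\xi_0,\xi_0):|s|\le\varepsilon\}.$$
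Rays are straight inside $\Omega$, so Theorem 2 shows that some ray has initial datum $(x_0,\xi_0)$.

Now let $\partial\Omega$ be smooth with no contact of infinite order. Generalized bicharacteristics are then unique and depend continuously on their initial point ([MS], [H, §24.3]). By Lemma 4 and the existence just proved, those issued from interior points project exactly onto the rays issued from interior points. Interior initial points are dense, and the set of rays is closed. This proves (d).

### The proof of (c)

Assume (U) and fix $T,\varepsilon'>0$. Choose a ray $\gamma_0$ issued from an interior point with $\int_0^Ta(\gamma_0)<\kappa(T)+\varepsilon'$, and take the corresponding wave packets. By uniqueness, for any $b$ the measure $\mathbb P$ is carried by the translates $\gamma_0(\cdot+s)$, $|s|\le\varepsilon$. For small $\varepsilon$, therefore,

$$\int_0^Ta(\gamma)\,dt\le\kappa(T)+2\varepsilon'\quad\text{on }\operatorname{supp}\mathbb P.\tag{24}$$

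With $b=0$, this gives $\inf\operatorname{spec}\mathcal G_T\le\kappa(T)$. So (2) implies $\kappa(T)>0$.

With $b=a$, put $v_h(t)=\frac i2(\Lambda+h^{-1})^{-1}\mathsf a\,w_h(t)$. Both $v_h$ and $\partial_tv_h$ are $O(h)$ on $[0,T]$. Direct substitution shows that $Z=e^{-it/h}(w_h(t),v_h(t))$ satisfies $\partial_tZ=\mathcal AZ+O(h)$. By Duhamel's formula, (4) and (24), and letting $\varepsilon'\to0$,
$$\|e^{T\mathcal A}\|^2\ge e^{-\kappa(T)}.$$
Letting $T\to\infty$ gives $r_*\le\kappa_\infty$. Together with $r_*\le r_{\rm sp}$ and (b), this proves $r_*=\min(r_{\rm sp},\kappa_\infty)$.

In particular, exponential decay forces $\kappa_\infty>0$, which is GCC in some time. The reverse implications in (c) are part (a). ∎
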